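\documentclass[12pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm,bm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bu}{\bm{u}}
\newcommand{\be}{\bm{e}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ai}{Ai}

\begin{document}

\title[Axisymmetric stability of pipe flow]{Linear stability of pipe flow under axisymmetric perturbations at every Reynolds number}
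\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1883, Reynolds observed the transition to turbulence in a circular pipe, although the laminar flow is believed to be linearly stable at every Reynolds number. Sexl and Pekeris studied the axisymmetric case of this question by asymptotic methods, and Chen, Wei and Zhang proved stability when the Reynolds number is large. Our first main result settles the axisymmetric case for all Reynolds numbers $1/\nu$, all wave numbers $k$ and all slip lengths, including the no-slip condition: every eigenvalue satisfies $\re\lambda<-\nu k^2$. Our second main result is the no-slip estimate $\re\lambda\le-\gamma_*(\nu+\nu k^2+\sqrt{\nu|k|})$, with an absolute constant $\gamma_*>0$. The fourth order problem for the poloidal modes is lifted to $\R^4$, where a Fourier--Hankel transform reduces it to the vanishing of an integral of Kummer's function against an increasing weight. We exclude this by showing that the primitive of that function traces a plane curve which always leaves the convex hull of its past. The proof uses no computer. Nonlinear stability under small axisymmetric perturbations follows at every Reynolds number.
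\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

\subsection{The stability problem for pipe flow}
Let $(r,\varphi,z)$ be cylindrical coordinates in the pipe $\{r<1\}$, and let $\nu>0$ be the inverse of the Reynolds number. The Hagen--Poiseuille flow with slip length $\ell\ge0$ is the steady solution
\[
U(r)\,\be_z,\qquad U(r)=1+2\ell-r^2 ,
\]
of the Navier--Stokes equations. The classical no-slip case is $\ell=0$. Linearizing about this flow leads to the eigenvalue problem
\begin{equation}\label{LNS}
\lambda\bu+U\partial_z\bu+U'u_r\be_z+\nabla p=\nu\Delta\bu,\qquad \dv\bu=0,
\end{equation}
with the boundary conditions
\begin{equation}\label{BC}
u_r=0,\qquad u_z+\ell\,\partial_ru_z=0,\qquad u_\varphi+\ell\,\partial_r(u_\varphi/r)=0\qquad\text{at }r=1 .
\end{equation}
We call $\lambda\in\C$ an \emph{axisymmetric eigenvalue with wave number $k\in\R$} if \eqref{LNS}--\eqref{BC} has a smooth solution with $\bu\not\equiv0$ for which $u_r,u_\varphi,u_z,p$ are functions of $r$ multiplied by $e^{ikz}$.

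In experiments, starting with those of Reynolds \cite{Rey83}, the flow becomes turbulent when $\nu$ is small. Yet no unstable eigenvalue has ever been found. It is a classical conjecture that there is none, whatever the value of $\nu$; see \cite{DR04, MT03, CWZ23}. This paper treats the axisymmetric case, which is the form in which Sexl \cite{Sex27} and Pekeris \cite{Pek48} studied the question.

\subsection{Earlier results}
Pekeris expressed the axisymmetric eigenvalues through confluent hypergeometric functions and computed their asymptotics. Numerical studies, among them \cite{DD69} and \cite{MT03}, support the conjecture up to Reynolds number $10^7$. On the rigorous side, the energy method gives stability for Reynolds numbers below about $81$ \cite{JC69}. Wang and Xie \cite{WX} proved that the steady linearized problem is uniquely solvable in the axisymmetric class for every flux, which concerns the single point $\lambda=0$. The strongest result on the spectrum is the following one, and it does not assume axisymmetry.

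\begin{theorema}[{\cite[Theorem 1.1]{CWZ23}}]\label{TA}
Let $\ell=0$ and consider perturbations of period $L$ in $z$. There are $c_0>0$, independent of $\nu$ and $L$, and $c_1>0$, independent of $\nu$, such that if $\nu(L+1)\le c_0$, then every eigenvalue of \eqref{LNS}--\eqref{BC} satisfies $\re\lambda\le-c_1\nu$.
\end{theorema}

Under the same smallness condition, \cite{CWZ23} also gives an enhanced rate of order $\sqrt{\nu/L}$ for the modes with $k\neq0$. The constant $c_0$ is not explicit. The intermediate Reynolds numbers, and the long waves with $|k|$ comparable to $\nu$, are not covered.

Two further works concern the axisymmetric no-slip problem. Gong and Guo \cite{GG} considered perturbations without swirl, in a preprint that we know only through \cite{CWZ23, WX}. Herron \cite{Her91} proposed an operator-theoretic argument for all Reynolds numbers, and part of the applied literature credits him with the result. As far as we recall, an error in that argument was later acknowledged in an erratum, but we have not been able to check this. In \cite{CWZ23} the axisymmetric case is proved anew, and only for small $\nu$. We know of no accepted proof for all $\nu$, and we use neither \cite{GG} nor \cite{Her91}.

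For plane Couette flow, stability at all Reynolds numbers is a theorem of Romanov \cite{Rom73}, which builds on the following fact about the Airy function.

\begin{theorema}[{\cite{Was53}; see also \cite{Rom73}}]\label{TB}
For every $y\in\R$ one has $\int_y^\infty\Ai(e^{i\pi/6}x)\,dx\ne0$.
\end{theorema}

Plane Poiseuille flow, on the other hand, is unstable above a critical Reynolds number, for which a rigorous enclosure is given in \cite{WB26}. Thus stability at the two ends of the range of $\nu$ cannot be expected to follow from a general principle, and it gives no information about the values in between.

\subsection{Main results}
Our first theorem holds without any restriction on the parameters.

\begin{theorem}\label{thm:main}
Let $\nu>0$, $k\in\R$ and $\ell\ge0$. Then every axisymmetric eigenvalue with wave number $k$ satisfies
\begin{equation}\label{main}
\re\lambda<-\nu k^2 .
\end{equation}
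\end{theorem}

In the no-slip case the gap can be bounded from below uniformly in both parameters.

\begin{theorem}\label{thm:rate}
Let $\ell=0$. There is an absolute constant $\gamma_*>0$ such that, for all $\nu>0$ and $k\in\R$, every axisymmetric eigenvalue with wave number $k$ satisfies
\begin{equation}\label{rate}
\re\lambda\le-\gamma_*\Big(\nu+\nu k^2+\sqrt{\nu|k|}\Big).
\end{equation}
\end{theorem}

The term $\sqrt{\nu|k|}$ has the order of the damping of the centre modes found in \cite{Pek48}. In the axisymmetric class, Theorem \ref{thm:rate} removes the smallness condition from Theorem \ref{TA} and from its enhanced version. Our constant $\gamma_*$ comes from a compactness argument and is not explicit.

\begin{corollary}\label{cor:nl}
Let $\ell=0$ and $\nu,L>0$, and consider the Navier--Stokes equations in the pipe of period $L$, driven by the mean pressure gradient of $U\be_z$. There are $\delta,C>0$, depending on $\nu$ and $L$, with the following property. If $\bu_0\in H^2\cap H^1_0$ is axisymmetric and solenoidal and $\|\bu_0\|_{H^2}\le\delta$, then the solution $U\be_z+\bu(t)$ with $\bu(0)=\bu_0$ is global, and
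\[
\|\bu(t)\|_{H^1}\le Ce^{-\gamma_*\nu t/2}\|\bu_0\|_{H^2},\qquad t\ge0 .
\]
\end{corollary}

These statements allow swirl. They say nothing about non-axisymmetric perturbations, for which the conjecture remains open outside the ranges quoted above.

Behind all of them is a one-dimensional result. For $\beta\ge0$ and $\zeta\in\C$ let $\psi$ be the solution of
\begin{equation}\label{kummer}
\psi''=\Big(i\beta+\frac\zeta s\Big)\psi,\qquad\psi(0)=0,\quad\psi'(0)=1 .
\end{equation}
It is given by a power series and is entire in $(s,\zeta,\beta)$. For $\beta>0$ and $\alpha^2=i\beta$ it is the Kummer function $se^{-\alpha s}\,{}_1F_1\big(1+\frac{\zeta}{2\alpha},2,2\alpha s\big)$.

\begin{theorem}\label{thm:hull}
Let $\beta\ge0$ and $\re\zeta=0$. For every $R>0$ there is $\eta\in\C$ such that
\begin{equation}\label{hull}
\re\Big(\bar\eta\int_s^R\psi\Big)>0\qquad\text{for all }0\le s<R .
\end{equation}
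\end{theorem}

In geometric terms, each point of the curve $R\mapsto\int_0^R\psi$ lies outside the convex hull of the points that precede it.

\subsection{Notation and conventions}
We write $\Delta_4=\partial_r^2+\frac3r\partial_r$ for the Laplacian on radial functions of $\R^4$, and $\|G\|^2=\int_0^1|G|^2r^3dr$. The first Dirichlet eigenvalues of the unit balls of $\R^2$ and $\R^4$ exceed $1$; in particular $\|G\|\le\|G'\|$ when $G(1)=0$. In Sections \ref{sec:pre}--\ref{sec:proofs}, the letters $C$ and $\delta$ stand for positive absolute constants whose values may vary.

\subsection{Strategy}
The first step has a parallel in the work of Do, Duong, Lam, Lu and Nguyen \cite{DDLLN} on the uncertainty principle for solenoidal fields. They regard the fourth order problem attached to a poloidal mode as a problem for radial functions in a higher dimension. A Fourier--Hankel transform then lowers its order, and Kummer's function appears in the solution. A similar reduction applies to the poloidal modes of \eqref{LNS}, with $\R^4$ as the higher dimensional space. The transform turns the eigenvalue problem into the equation
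\[
\int_0^1h\psi\,ds+2\ell\,h(1)\psi(1)=0 ,
\]
where $h$ is the Hankel kernel at the imaginary frequency $ik$. For $\ell=0$ this is, in substance, the dispersion relation of Pekeris \cite{Pek48}. In \cite{DDLLN} the reduced problem is self-adjoint and is solved by a Laguerre expansion. Ours is not self-adjoint, and the rest of the argument is different.

We use only that $h$ is positive and nondecreasing. An integration by parts, as in P\'olya's work on the zeros of Fourier integrals \cite{Pol18}, then shows that \eqref{hull} rules out solutions with $\re\zeta=0$. A continuity argument in $\beta$ rules out $\re\zeta>0$.

To prove \eqref{hull} we observe that the curve $\int\psi$ has at most one inflection point. Before that point its curvature is monotone, and we argue as in the Tait--Kneser theorem \cite{GTT13}. After it, the concavity of the potential yields two positivity properties. These reduce the problem to one scale invariant inequality: the height gained in the first half-turn after the inflection point exceeds the length of the whole arc before it.

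Section \ref{sec:pre} contains the basic identities and the case of monotone curvature. The reduction is carried out in Section \ref{sec:red}. Theorem \ref{thm:hull} is proved in Section \ref{sec:hull}, and the stability results in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:pre}

\subsection{Modulus and phase}
In this section and in Section \ref{sec:hull} we take $\zeta=-ic$ with $c\in\R$, so that
\begin{equation}\label{V}
\psi''=iV\psi,\qquad V(s):=\beta-\frac cs .
\end{equation}
Put
\[
f:=|\psi|,\qquad n:=f^2,\qquad J:=\im(\bar\psi\psi'),\qquad P:=|\psi'|^2 .
\]
Since $V$ is real, differentiation gives
\begin{equation}\label{ids}
n''=2P,\qquad P'=2VJ,\qquad J'=Vn ,
\end{equation}
and $n(0)=n'(0)=J(0)=0$, $P(0)=1$. Hence $n>0$ and $n'>0$ on $(0,\infty)$. We can therefore write $\psi=fe^{i\theta}$ with $\theta$ smooth and $\theta(0)=0$, and then
\begin{equation}\label{polar}
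J=f^2\theta',\qquad f''=(\theta')^2f .
\end{equation}
Thus $f$ is increasing and convex. As $f(0)=0$, the function $a:=f'/f$ satisfies $a(s)\ge1/s$.

Suppose that $V\not\equiv0$. The sign of $J$ is read off from $J'=Vn$.
\begin{itemize}
\item If $c\le0$ or $\beta=0$, then $V$ has a constant sign and $|V|$ is nonincreasing. The function $J$ has the same sign as $V$, and we set $s_c=s_0=\infty$.
\item If $c>0$ and $\beta>0$, then $V$ is increasing and concave, and it vanishes at $s_c:=c/\beta$. The function $J$ decreases on $(0,s_c)$ and then increases to $+\infty$. It has a unique zero $s_0>s_c$, and $V(s_0)>0$.
\end{itemize}
The curve $\int\psi$ has speed $f$ and direction $\theta$. Its radius of curvature is
\[
\varrho:=\frac f{|\theta'|}=\frac{f^3}{|J|},
\]
and $s_0$, when finite, is its inflection point.

\subsection{The arc of monotone curvature}

\begin{lemma}\label{lem:spiral}
Let $V\not\equiv0$ and let $R\le s_0$ be finite. Then
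\[
\int_s^Rf(s')\sin|\theta(R)-\theta(s')|\,ds'>0\qquad\text{for all }0\le s<R .
\]
Consequently \eqref{hull} holds with $\eta=-ie^{i\theta(R)}$ if $J>0$ on $(0,R)$, and with $\eta=ie^{i\theta(R)}$ if $J<0$ on $(0,R)$.
\end{lemma}

\begin{proof}
We first show that $\varrho$ is strictly increasing on $(0,s_0)$. By \eqref{polar}, $f'$ is strictly increasing there, so that $f(s)^3=3\int_0^sf^2f'<3f'(s)\int_0^sf^2$. On $(0,s_c)$ the function $|V|$ is nonincreasing, and hence
\[
3f'|J|\ge3f'|V|\int_0^sf^2>|V|f^3 .
\]
This says that $\varrho'>0$. On $(s_c,s_0)$, $f$ increases and $|J|$ decreases.

Now take $x=|\theta(R)-\theta(s')|$ as the variable of integration. The integral becomes $\int_0^{x_0}g(x)\sin x\,dx$, where $g=\varrho(s')$ is positive, integrable and strictly decreasing in $x$. Extending $g$ by zero, we find that it equals
\[
\sum_{m\ge0}\int_0^\pi\big[g(x+2m\pi)-g(x+2m\pi+\pi)\big]\sin x\,dx>0 .\qedhere
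\]
\end{proof}

\section{Poloidal modes: the Fourier--Hankel reduction}\label{sec:red}

\subsection{Lifting to four dimensions}
Let $\lambda$ be an axisymmetric eigenvalue. Complex conjugation replaces $(\lambda,k)$ by $(\bar\lambda,-k)$, so we may assume $k\le0$. We omit the factor $e^{ikz}$ and set
\begin{equation}\label{par}
\beta:=\frac{|k|}{4\nu},\qquad 4\zeta:=k^2+\frac{\lambda+ik(1+2\ell)}{\nu},\qquad\text{so that}\quad\re\lambda=\nu\,(4\re\zeta-k^2).
\end{equation}
The toroidal part $u_\varphi\be_\varphi$ and the poloidal part $u_r\be_r+u_z\be_z$ decouple in \eqref{LNS}--\eqref{BC}, and at least one of them is nonzero.

For the toroidal part, $\Gamma:=u_\varphi/r$ is a smooth radial function on the unit ball of $\R^4$, and
\begin{equation}\label{tor}
\Delta_4\Gamma=4(\zeta+i\beta r^2)\Gamma,\qquad\Gamma(1)+\ell\,\Gamma'(1)=0 .
\end{equation}
Multiplying by $\bar\Gamma r^3$ and integrating, we get
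\begin{equation}\label{toren}
4\re\zeta\,\|\Gamma\|^2=-\|\Gamma'\|^2-\ell\,|\Gamma'(1)|^2 .
\end{equation}
If $\Gamma\not\equiv0$, then $\re\zeta<0$, and $4\re\zeta\le-1$ when $\ell=0$.

If $k=0$, then $u_r=0$, and $u_z$ is an eigenfunction of $\nu\Delta$ on the disc with the boundary condition \eqref{BC}. Again $\lambda<0$, and $\lambda\le-\nu$ when $\ell=0$.

It remains to consider the poloidal part for $k<0$. It can be written as
\[
u_r=-ikr\phi,\qquad u_z=2\phi+r\phi' ,
\]
with $\phi$ smooth and radial on the unit ball of $\R^4$. Its vorticity is $iku_r-u_z'=r\Omega$, where $\Omega:=(k^2-\Delta_4)\phi$. When we take the curl of \eqref{LNS}, the terms containing derivatives of $U$ add up to $(U'/r-U'')u_r=0$. This cancellation is classical \cite{Sex27}. We obtain the fourth order problem
\begin{equation}\label{pol}
\Delta_4\Omega=4(\zeta+i\beta r^2)\Omega,\qquad\Omega=(k^2-\Delta_4)\phi,\qquad\phi(1)=0,\qquad\phi'(1)=\ell\,\Omega(1).
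\end{equation}

\subsection{The Hankel transform}
Up to a constant factor, the Fourier transform of a radial function $G$ on the unit ball of $\R^4$, extended by zero, is the entire function
\[
\widehat G(\xi)=\int_0^1G(r)\,j(\xi r)\,r^3dr,\qquad j(x):=\frac{2J_1(x)}x ,
\]
where $J_1$ is the Bessel function. At the frequency $\xi=ik$ the kernel is
\begin{equation}\label{h}
j(ikr)=h(r^2),\qquad h(s):=\sum_{m\ge0}\frac{(k^2s/4)^m}{m!\,(m+1)!}.
\end{equation}
The function $h$ is positive and nondecreasing on $[0,1]$. With $\psi$ as in \eqref{kummer}, we define
\begin{equation}\label{D}
D(\zeta,\beta):=\int_0^1h\psi\,ds+2\ell\,h(1)\psi(1).
\end{equation}

\begin{proposition}\label{prop:red}
Let $k\in\R$, $\ell\ge0$ and $\beta\ge0$ be arbitrary. Problem \eqref{pol} has a solution $\phi\not\equiv0$ if and only if $D(\zeta,\beta)=0$. In that case
\begin{equation}\label{apriori}
\re\zeta\le3\beta-\tfrac14,\qquad|\im\zeta|\le3\beta .
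\end{equation}
\end{proposition}

\begin{proof}
With $s=r^2$ one has $\Delta_4\Omega=4(s\Omega)_{ss}$. Hence the smooth solutions of the first equation in \eqref{pol} are the multiples of $\Omega=\psi(r^2)/r^2$. For this $\Omega$, let $\phi$ be the unique solution of $(k^2-\Delta_4)\phi=\Omega$ with $\phi(1)=0$. Since $\Delta_4[j(\xi r)]=-\xi^2j(\xi r)$, Green's formula gives
\[
\widehat\Omega(\xi)=(\xi^2+k^2)\,\widehat\phi(\xi)-\phi'(1)\,j(\xi).
\]
At $\xi=ik$ the term containing $\widehat\phi$ disappears, and we are left with $\frac12\int_0^1h\psi\,ds=-h(1)\phi'(1)$. The last condition in \eqref{pol} is therefore equivalent to $D(\zeta,\beta)=0$.

Suppose that it holds, and put $E:=\int_0^1\Omega\bar\phi\,r^3dr=\|\phi'\|^2+k^2\|\phi\|^2>0$. Multiplying the first equation in \eqref{pol} by $\bar\phi r^3$ and integrating by parts twice, we get
\[
4\zeta E=-\Big(\|\Omega\|^2-k^2E+\ell\,|\Omega(1)|^2\Big)-4i\beta\int_0^1r^2\,\Omega\bar\phi\,r^3dr .
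\]
From $(1+k^2)\|\phi\|^2\le E\le\|\Omega\|\|\phi\|$ we obtain $\|\Omega\|^2\ge(1+k^2)E$. So the bracket is real and at least $E$. One integration by parts bounds the modulus of the last integral by $E+2\|\phi'\|\|\phi\|\le3E$. This gives \eqref{apriori}.
\end{proof}

\section{The convex hull property: proof of Theorem \ref{thm:hull}}\label{sec:hull}

If $V\equiv0$, then $\psi=s$ and we take $\eta=1$. In view of Lemma \ref{lem:spiral}, we may assume throughout this section that $\beta>0$, $c>0$ and $R>s_0$.

\subsection{Before the inflection point}

\begin{lemma}\label{lem:logconc}
The function $a=f'/f$ is nonincreasing on $(0,s_0]$.
\end{lemma}

\begin{proof}
By \eqref{polar}, $a'=(\theta')^2-a^2$. So we must show that $f'\ge f|\theta'|$, or equivalently $ff'\ge|J|$. On $[s_c,s_0]$, $ff'$ increases and $|J|$ decreases. It is therefore enough to consider $s\le s_c$.

\emph{Step 1: the function $\omega:=V'f^2/|\theta'|=cf^4/(s^2|J|)$ is nondecreasing on $(0,s_c]$.} Fix $s$, write $a=a(s)$, and let $I:=(s-\frac1a,s)\subset(0,s)$. By convexity $f(s')\ge f(s)\big(1-a(s-s')\big)$, so that $\int_If\ge f(s)/(2a)$. For $s'\le s$ we have $|V(s')|=(c-\beta s')/s'\ge s|V(s)|/s'$. The Cauchy--Schwarz inequality now yields
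\[
|J(s)|\ge s|V(s)|\int_I\frac{f^2}{s'}\,ds'\ge s|V(s)|\,\frac{\big(\int_If\big)^2}{\int_Is'\,ds'}\ge\frac{s|V(s)|f(s)^2}{4as-2}.
\]
Hence $\omega'/\omega=4a-\frac2s-|V|f^2/|J|\ge0$. Since $f\sim s$ and $|J|\sim cs^2/2$ as $s\to0$, we also have $\omega(0^+)=2$.

\emph{Step 2: conclusion.} Equation \eqref{V} gives $(\psi')^2-iV\psi^2=1-i\int_0^sV'\psi^2$. We multiply by $e^{-2i\theta(s)}$ and take real parts. Using $V'f^2=-\omega\theta'$ and integrating by parts, we find
\begin{align*}
(f')^2-f^2(\theta')^2&=\cos2\theta(s)-\int_0^s\omega(s')\,\frac{d}{ds'}\sin^2\big(\theta(s')-\theta(s)\big)\,ds'\\
&=\cos2\theta(s)+2\sin^2\theta(s)+\int_0^s\omega'(s')\sin^2\big(\theta(s')-\theta(s)\big)\,ds'\ \ge\ 1 .\qedhere
\end{align*}
\end{proof}

We now normalize at the inflection point. Let $a_0:=a(s_0)$ and $t_0:=a_0s_0$, and use the variable $t=a_0(s-s_0)\in[-t_0,\infty)$. We divide $\psi$ by $\psi(s_0)$ and $V$ by $a_0^2$, and keep the same letters for the new functions. Property \eqref{hull} is unaffected, and from now on $R>0$ denotes the endpoint in the variable $t$. The identities \eqref{ids} and \eqref{polar} still hold, $V$ is increasing and concave, and
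\begin{equation}\label{norm}
\psi(0)=\psi'(0)=1,\qquad\theta(0)=J(0)=0,\qquad V(0)>0,\qquad J>0\ \text{ on }(0,\infty).
\end{equation}
Lemma \ref{lem:logconc} gives $f(t)\le e^t$ for $t\le0$. Together with Lemma \ref{lem:spiral}, this shows that
\begin{equation}\label{past}
\Big|\int_\tau^0\psi\Big|\le1\quad\text{and}\quad\im\int_\tau^0\psi>0\qquad\text{for }-t_0\le\tau<0 .
\end{equation}
The arc before the inflection point also limits the size of the potential after it.

\begin{lemma}\label{lem:Vbound}
One has $V(\frac35)\le\sqrt{492}<\frac{200}9$.
\end{lemma}

\begin{proof}
For $-t_0<t\le0$ let $W(t):=\int_t^0V$. By \eqref{ids} and two integrations by parts,
\begin{equation}\label{W}
1=P(0)\ge2\int_{-t_0}^0VJ\,dt=2\int_{-t_0}^0WVn\,dt=\int_{-t_0}^0W^2n'\,dt .
\end{equation}
There are no boundary terms: $W(0)=0$, and at $-t_0$ the function $W$ tends to $-\infty$ logarithmically while $J$ and $n$ vanish quadratically.

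For $x\in[0,1)$ define $\tau(x)\ge0$ by $f(-\tau(x))=1-x$. Since $f$ is increasing and convex with $f(0)=f'(0)=1$, the function $\tau$ is increasing and convex with $\tau(0)=0$ and $\tau'(0)=1$. In particular $\tau(x)\ge x$. Put
\[
g(x):=\frac{W(-\tau(x))}{\tau(x)}=\int_0^1V\big(-y\,\tau(x)\big)\,dy .
\]
Then $g$ is decreasing and concave, $g(0)=V(0)>0$, $g'(0)=-\frac12V'(0)$, and $g(x)\to-\infty$ as $x\to1$. Let $d\in(0,1)$ be the zero of $g$, and let $\kappa:=V(0)/d$. By concavity,
\[
|g(x)|\ge\kappa|x-d|\quad\text{on }[0,1),\qquad V'(0)\le2\kappa .
\]
Changing variables in \eqref{W}, with $n=(1-x)^2$, we obtain
\[
1\ge\kappa^2\int_0^1x^2(x-d)^2\,2(1-x)\,dx=\kappa^2\Big(\frac1{15}-\frac d5+\frac{d^2}6\Big).
\]
On the other hand, $V(\frac35)\le V(0)+\frac35V'(0)\le\kappa(d+\frac65)$. The lemma follows from the identity
\[
492\Big(\frac1{15}-\frac d5+\frac{d^2}6\Big)-\Big(d+\frac65\Big)^2=\Big(9d-\frac{28}5\Big)^2 .\qedhere
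\]
\end{proof}

\subsection{After the inflection point}
For $t\ge0$ the potential is positive, increasing and concave, so that
\begin{equation}\label{conc}
V(t')\ge\frac{t'}t\,V(t)\quad\text{and}\quad V(t')\ge t'\,V'(t)\qquad\text{for }0\le t'\le t .
\end{equation}
Given $\tau\ge-t_0$, we define $\Psi_\tau$ and the real functions $X_\tau,Y_\tau$ by
\[
\Psi_\tau(t):=\int_\tau^t\psi,\qquad X_\tau+iY_\tau:=\overline{\Psi_\tau}\,\psi .
\]
Then $2X_\tau=(|\Psi_\tau|^2)'$ and $(X_\tau+iY_\tau)'=n+\overline{\Psi_\tau}\psi'$. One more differentiation gives
\begin{equation}\label{XY}
X_\tau''=\tfrac32n'-VY_\tau,\qquad Y_\tau''=J+VX_\tau .
\end{equation}
At $t=\tau\ge0$ we have $X_\tau=Y_\tau=Y_\tau'=0$ and $X_\tau'=n(\tau)$.

\begin{lemma}\label{lem:future}
The following two statements hold.
\begin{itemize}
\item[(i)] $Y_\tau(t)>0$ for $0\le\tau<t$.
\item[(ii)] $X_0>0$ on $(0,\infty)$, and $Y_0/f$ is increasing there.
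\end{itemize}
\end{lemma}

\begin{proof}
(i) Integrating the second equation in \eqref{XY}, we get
\[
Y_\tau'=\frac12V|\Psi_\tau|^2+\frac12\int_\tau^t\big(2J-V'|\Psi_\tau|^2\big).
\]
Since $f$ is increasing, $\int_0^tf\le tf(t)$. Hence $|\Psi_\tau(t)|^2\le\big(\int_0^tf\big)^2\le2\int_0^tt'n(t')\,dt'$. By \eqref{conc},
\[
V'(t)|\Psi_\tau(t)|^2\le2\int_0^tVn=2J(t).
\]
Thus $Y_\tau'\ge\frac12V|\Psi_\tau|^2$, which proves (i).

(ii) Write $X=X_0$, $Y=Y_0$ and $M(t):=\int_0^t(n-1)$. By (i) and \eqref{XY} we have $X''\le\frac32n'$, and therefore $X\le t+\frac32M$. Since $n$ is convex and $n(0)=1$, the quotient $(n-1)/t$ is nondecreasing. As $\int_0^t(t'-\frac23t)\,t'\,dt'=0$, it follows that $\int_0^tt'(n-1)\,dt'\ge\frac23tM$. Using \eqref{conc}, we deduce
\[
J\ge\frac{V(t)}t\int_0^tt'n\,dt'\ge V\Big(\frac t2+\frac23M\Big)\ge\frac49VX .
\]
Consequently
\begin{equation}\label{Ybound}
Y''\le\frac{13}4J,\qquad Y'\le\frac{13}4\int_0^tJ .
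\end{equation}
Next, $2V'(t)J(t)\le n(t)\int_0^t2V'V\le V^2n$. This implies
\[
\Big(VJ-3V'\int_0^tJ\Big)'=V^2n-2V'J-3V''\int_0^tJ\ge0 ,
\]
so that $V'\int_0^tJ\le\frac13VJ$. Combining this with \eqref{Ybound}, $V''Y\le0$ and \eqref{ids}, we arrive at
\[
(VY)''\le VY''+2V'Y'\le\frac{65}{12}VJ\le6VJ=\frac32n''' .
\]
By \eqref{XY} this means that $X''$ is convex. Moreover $X(0)=0$, $X'(0)=1$ and $X''(0)=X'''(0)=3$. Hence $X>0$ on $(0,\infty)$.

Finally, $(X+iY)/f=\overline{\Psi_0}\,e^{i\theta}$. Differentiating and taking imaginary parts gives $(Y/f)'=\theta'X/f>0$.
\end{proof}

\subsection{The first half-turn}

\begin{lemma}\label{lem:height}
Let $T>0$ be such that $\theta(T)=\pi$. Then $H:=\im\int_0^T\psi>1$.
\end{lemma}

\begin{proof}
Write $\psi=\psi_1+i\psi_2$ with $\psi_1,\psi_2$ real, and let
\[
\cK g(t):=\int_0^t(t-t')V(t')g(t')\,dt',\qquad w:=\cK(1+t).
\]
By \eqref{norm}, $\psi_1=1+t-\cK\psi_2$ and $\psi_2=\cK\psi_1$. Hence $\psi_2=w-\cK^2\psi_2$. On $[0,T]$ we have $\psi_2\ge0$, so $\psi_2\le w$, and therefore
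\begin{equation}\label{alt}
\psi_2\ge w-\cK^2w\qquad\text{on }[0,T].
\end{equation}
Define $\rho>0$ by $\rho^2V(\frac23\rho)=18$. The left-hand side is increasing in $\rho$, and Lemma \ref{lem:Vbound} gives $(\frac9{10})^2V(\frac35)<18$. Thus $\rho>\frac9{10}$.

\emph{Step 1: $T>\rho$.} Suppose that $g\ge0$ and that $g/t^m$ is nondecreasing. Then $\cK g/t^{m+2}$ is nondecreasing, and Jensen's inequality for the concave function $V$ gives
\[
\cK g(t)\le t^2g(t)\int_0^1(1-y)\,y^m\,V(ty)\,dy\le\frac{t^2g(t)}{(m+1)(m+2)}\,V\Big(\frac{m+1}{m+3}\,t\Big).
\]
The case $m=0$ shows that $w/t^2$ is nondecreasing. We apply the estimate to $w$ with $m=2$, and to $\cK w$ with $m=4$. By \eqref{conc}, $V(\frac57\rho)\le\frac{15}{14}V(\frac23\rho)$. Hence, for $0<t\le\rho$,
\[
\cK^2w\le\frac{t^4\,V(\frac35t)\,V(\frac57t)}{360}\,w\le\frac{18^2}{360}\cdot\frac{15}{14}\,w=\frac{27}{28}\,w .
\]
Since $\psi_2(T)=0$, \eqref{alt} forces $T>\rho$.

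\emph{Step 2: a kernel bound.} Let $v(x):=\rho^2V(\rho x)$, so that $v(\frac23)=18$, and write $y=1-x$. By Step 1, \eqref{alt} and Fubini's theorem,
\begin{equation}\label{Hlow}
H\ge\int_0^\rho(w-\cK^2w)\,dt=\rho\int_0^1v(x)(1+\rho x)\Big[\frac{y^2}2-N(x)\Big]dx ,
\end{equation}
where
\[
N(x):=\iint_{x<x_2<x_3<1}\frac{(1-x_3)^2}2\,(x_3-x_2)(x_2-x)\;v(x_2)v(x_3)\,dx_2\,dx_3 .
\]
The weight multiplying $v(x_2)v(x_3)$ is a Dirichlet density in the three gaps, with parameters $(2,2,3)$. Its total mass is $y^6/720$. The mean values of $x_2$ and $x_3$ with respect to it are $1-\frac57y$ and $1-\frac37y$.

The function $v$ is positive, increasing and concave. So its tangent line at $\frac23$ has the form $18(1-\gamma)+27\gamma x$ with $\gamma\in[0,1]$, and it lies above $v$. Using $x_2x_3\le\frac12(x_2+x_3)$, we get
\[
v(x_2)v(x_3)\le324\,(1-\gamma)^2+\frac{729}2\big(1-(1-\gamma)^2\big)(x_2+x_3).
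\]
Since $y(2-\frac87y)\le\frac78$ and $\frac{729}2\cdot\frac78<324$, we conclude that
\[
N(x)\le\frac{y^6}{720}\max\Big\{324,\ \frac{729}2\Big(2-\frac87y\Big)\Big\}\le\frac9{20}\,y^5 .
\]

\emph{Step 3: conclusion.} By Step 2, the bracket in \eqref{Hlow} is at least $\frac12y^2(1-\frac9{10}y^3)\ge0$. Furthermore $\rho>\frac9{10}$, and \eqref{conc} gives
\[
v(x)\ge\min\{27x,18\}=27(1-y)-27\big(\tfrac13-y\big)_+ .
\]
Therefore
\begin{align*}
H&\ge\frac{243}{20}\bigg[\int_0^1(1-y)\Big(1+\frac9{10}(1-y)\Big)y^2\Big(1-\frac9{10}y^3\Big)dy-\frac{19}{10}\int_0^{1/3}\Big(\frac13-y\Big)y^2dy\bigg]\\
&=\frac{243}{20}\bigg[\frac1{12}+\frac9{10}\cdot\frac1{30}-\frac9{10}\cdot\frac1{42}-\frac{81}{100}\cdot\frac1{168}-\frac{19}{10}\cdot\frac1{972}\bigg]\\
&=\frac{243}{20}\Big[\frac{209}{2400}-\frac{19}{9720}\Big]>1.03 .\qedhere
\end{align*}
\end{proof}

\subsection{Conclusion}
We have to find $\eta$ such that $\re\big(\bar\eta\,\Psi_\tau(R)\big)>0$ for all $\tau\in[-t_0,R)$. Recall that $\theta$ is strictly increasing on $[0,\infty)$.

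If $\theta(R)\le\pi$, we take $\eta=i$. Then $\im\psi>0$ on $(0,R)$, and \eqref{past} takes care of the values $\tau<0$.

If $\theta(R)>\pi$, we take $\eta=-i\psi(R)$, for which $\re\big(\bar\eta\,\Psi_\tau(R)\big)=Y_\tau(R)$. For $\tau\ge0$ this is positive by Lemma \ref{lem:future}(i). Now let $\tau<0$, and let $T<R$ be the point where $\theta(T)=\pi$. Since $\psi(T)=-f(T)$, we have $Y_0(T)/f(T)=H$. By \eqref{past}, Lemma \ref{lem:future}(ii) and Lemma \ref{lem:height},
\[
\frac{Y_\tau(R)}{f(R)}\ge\frac{Y_0(R)}{f(R)}-\Big|\int_\tau^0\psi\Big|\ge H-1>0 .
\]
Theorem \ref{thm:hull} is proved. \qed

\section{Stability of pipe flow: proofs of Theorems \ref{thm:main} and \ref{thm:rate}}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}
By \eqref{par}, the claim is that $\re\zeta<0$. The toroidal modes and the case $k=0$ were treated in Section \ref{sec:red}. By Proposition \ref{prop:red}, it remains to show that, for fixed $k$ and $\ell$,
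\begin{equation}\label{nozero}
D(\zeta,\beta)\ne0\qquad\text{whenever }\re\zeta\ge0\text{ and }\beta\ge0 .
\end{equation}

Suppose first that $\re\zeta=0$, and let $\eta$ be given by Theorem \ref{thm:hull} with $R=1$. Dividing \eqref{hull} by $1-s$ and letting $s\to1$, we see that $\re(\bar\eta\psi(1))\ge0$. An integration by parts gives
\[
D(\zeta,\beta)=h(0)\int_0^1\psi+\int_0^1h'(s)\Big(\int_s^1\psi\Big)ds+2\ell\,h(1)\psi(1).
\]
Since $h>0$ and $h'\ge0$, it follows that $\re(\bar\eta D)>0$. So $D$ has no zero on the imaginary axis.

Now fix $\beta_0>0$, let $\beta$ vary in $[0,\beta_0]$, and consider the half-disc
\[
\big\{\zeta:\ \re\zeta>0,\ |\zeta|<6\beta_0+1\big\}.
\]
By \eqref{apriori} and the previous paragraph, it contains every zero of $D(\cdot,\beta)$ with $\re\zeta\ge0$, and there is no zero on its boundary. The function $D$ is entire in $\zeta$ and jointly continuous. By the argument principle, the number of zeros in the half-disc does not depend on $\beta$. For $\beta=0$ this number is zero, again by \eqref{apriori}. This proves \eqref{nozero}. \qed

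\subsection{Perturbation to the left of the imaginary axis}
For Theorem \ref{thm:rate} we return to the variable $s$ and to the function $\psi$ of \eqref{V}, with $a=f'/f$. The inverse of its local length scale is
\[
A(s):=\frac1s+|V(s)|^{1/2}+|V'(s)|^{1/3}.
\]
We shall use the following rescaling twice. Consider a sequence of parameters $(\beta,c,s)$ along which $sA\to\infty$, where $A=A(s)$. We have $V(s')=V(s)-V'(s)(s-s')s/s'$. Hence, along a subsequence and locally uniformly in $x\ge0$,
\begin{equation}\label{blow}
A^{-2}\,V\Big(s-\frac xA\Big)\longrightarrow v-\sigma x,\qquad\text{where }v,\sigma\in\R,\quad|v|^{1/2}+|\sigma|^{1/3}=1 .
\end{equation}

\begin{lemma}\label{lem:growth}
For all $\beta\ge0$, $c\in\R$ and $0<s'<s$,
\begin{equation}\label{growth}
a(s)\ge\delta A(s),\qquad\int_{s'}^sa\ge\delta\big(A(s)(s-s')\big)^{2/3}-C,\qquad sA(s)^2\ge\tfrac12\sqrt\beta .
\end{equation}
\end{lemma}

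\begin{proof}
Suppose that $a(s)/A(s)\to0$ along a sequence of parameters. Since $a\ge1/s$, we have $sA\to\infty$, and \eqref{blow} applies. The functions $x\mapsto\psi(s-x/A)/\psi(s)$ have modulus at most $1$, and by convexity at least $1-xa(s)/A$. By their differential equation, a subsequence converges in $C^1_{\rm loc}$ to a solution of $g''=i(v-\sigma x)g$ with $|g|\equiv1$. Then $2|g'|^2=(|g|^2)''=0$. So $g$ is constant and $v=\sigma=0$, a contradiction. This proves the first inequality.

The second inequality follows from the first by integration, once we know that
\begin{equation}\label{slow}
A(s')\ge\tfrac15A(s)\big(1+A(s)(s-s')\big)^{-1/3}.
\end{equation}
One of the three terms of $A(s)$ is at least $\frac13A(s)$. If it is the first or the third, \eqref{slow} is clear, since these terms are nonincreasing in $s$. If it is the second, \eqref{slow} is clear when $|V(s')|\ge\frac12|V(s)|$. In the remaining case, the monotonicity of $|V'|$ gives $|V'(s')|(s-s')\ge\frac12|V(s)|\ge\frac1{18}A(s)^2$, and \eqref{slow} follows.

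For the third inequality, if $s\sqrt\beta\le1$ we use $sA^2\ge1/s$. If $s\sqrt\beta>1$ and $|V(s)|\ge\beta/2$, we use $sA^2\ge s|V|$. Otherwise $V'(s)\ge\beta/(2s)$, and we use $sA^2\ge s|V'|^{2/3}$.
\end{proof}

\begin{lemma}\label{lem:pert}
There is an absolute constant $\varepsilon_0>0$ with the following property. Let $0\le\mu\le\varepsilon_0\sqrt\beta$, and let $\tilde\psi$ be the solution of \eqref{kummer} with $\zeta=-\mu-ic$. Then $\tilde\psi$ has no zero in $(0,\infty)$, and
\begin{equation}\label{decay}
|\tilde\psi(s')|\le C\,|\tilde\psi(s)|\exp\Big(-\delta\big(A(s)(s-s')\big)^{2/3}\Big)\qquad\text{for }0<s'<s .
\end{equation}
\end{lemma}

\begin{proof}
Put $Z:=\tilde\psi'/\tilde\psi-\psi'/\psi$. This function is bounded near $0$, so $|Z|\le a/2$ for small $s$. Suppose that $\tilde\psi\neq0$ and $|Z|\le a/2$ on an interval $(0,s)$. Then $|\tilde\psi|$ is increasing there, and $\tilde\psi(s)\ne0$. Integrating $(\tilde\psi'\psi-\tilde\psi\psi')'=-\mu\tilde\psi\psi/s$, and using that $f(s')/s'$ is nondecreasing, we get
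\[
|Z(s)|\le\frac\mu{f(s)}\int_0^s\frac{f(s')}{s'}\,ds'\le\frac\mu{f(s)}\Big[f\Big(\frac s2\Big)+\frac2s\int_0^sf\Big].
\]
The three inequalities in \eqref{growth} now give
\[
|Z(s)|\le\frac{C\mu}{sA(s)}\le C\varepsilon_0A(s)\le C\varepsilon_0\,a(s).
\]
If $\varepsilon_0$ is small, this is less than $a(s)/4$. By continuity, $\tilde\psi\ne0$ and $|Z|\le a/2$ on all of $(0,\infty)$. Hence $(\log|\tilde\psi|)'\ge a/2$, and \eqref{decay} follows from \eqref{growth}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rate}}
Let $\ell=0$. The case $k=0$ was settled in Section \ref{sec:red}. By \eqref{par} and Theorem \ref{thm:main}, we have
\[
-\nu^{-1}\re\lambda=k^2+4\mu,\qquad\text{where }\zeta=-\mu-ic,\quad\mu>0 .
\]
Since $\nu\sqrt\beta=\frac12\sqrt{\nu|k|}$, it suffices to prove that $k^2+4\mu\ge\delta(1+\sqrt\beta)$. Suppose, on the contrary, that along a sequence of eigenvalues
\begin{equation}\label{contra}
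k^2+4\mu=o\big(1+\sqrt\beta\big).
\end{equation}
Let $\tilde\psi$ be the corresponding solutions of \eqref{kummer}. A toroidal mode satisfies $\tilde\psi(1)=0$ by \eqref{tor}, and a poloidal mode satisfies $\int_0^1h\tilde\psi=0$ by Proposition \ref{prop:red}. After passing to a subsequence, there are two cases.

\emph{Case 1: $\beta$ stays bounded.} Then $k\to0$ and $\mu\to0$. Toroidal modes are excluded by \eqref{toren}, and $c$ stays bounded by \eqref{apriori}. Since $h\to1$ uniformly, we obtain in the limit a solution of \eqref{V} with $\int_0^1\psi=0$. This contradicts Theorem \ref{thm:hull}.

\emph{Case 2: $\beta\to\infty$.} By \eqref{contra}, Lemma \ref{lem:pert} eventually applies. It gives $\tilde\psi(1)\ne0$, so the modes are poloidal. Let $A:=A(1)$. Since $|V(1)|+|V'(1)|=|\beta-c|+|c|\ge\beta$, we have $A\ge\delta\beta^{1/3}$. It follows that
\[
A\to\infty,\qquad\mu/A^2\to0,\qquad k/A\to0 .
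\]
Consider the functions $\tilde g(x):=\tilde\psi(1-x/A)/\tilde\psi(1)$ on $[0,A]$. By \eqref{decay} they are bounded by $Ce^{-\delta x^{2/3}}$. By \eqref{blow}, a subsequence converges locally uniformly to a decaying solution of
\[
g''=i(v-\sigma x)g,\qquad g(0)=1,\qquad(v,\sigma)\ne(0,0).
\]
The kernel $h(r^2)=j(ikr)$ is the mean of $e^{kX_1}$ over the sphere $|X|=r$ of $\R^4$. Hence $e^{-|k|(1-r)}\le h(r^2)/h(1)\le1$, and $h(1-x/A)/h(1)\to1$ for each $x$. By dominated convergence,
\[
0=\frac A{h(1)\tilde\psi(1)}\int_0^1h\tilde\psi\,ds\longrightarrow\int_0^\infty g\,dx .
\]
If $\sigma=0$, then $g$ is a decaying exponential, and its integral is not zero. If $\sigma\ne0$, then after a dilation, and a conjugation if $\sigma>0$, the function $g$ is a nonzero multiple of $\Ai(e^{i\pi/6}(x+y))$ for some $y\in\R$. Its integral is not zero by Theorem \ref{TB}. This contradiction completes the proof. \qed

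\subsection{Proof of Corollary \ref{cor:nl}}
Let $\mathcal X$ be the space of axisymmetric solenoidal $L^2$ fields in the periodic pipe that are tangent to the wall. Let $\mathbb P$ be the Leray projection and $S$ the Stokes operator on $\mathcal X$. The perturbation solves
\[
\partial_t\bu+\mathcal L\bu=-\mathbb P(\bu\cdot\nabla\bu),\qquad\mathcal L\bu:=\nu S\bu+\mathbb P\big(U\partial_z\bu+U'u_r\be_z\big).
\]
The operator $\mathcal L$ is a first order perturbation of $\nu S$, so it is sectorial and has compact resolvent. It commutes with the translations in $z$. Hence each of its eigenspaces contains a mode with a wave number $k\in\frac{2\pi}L\mathbb Z$, and this mode is smooth by elliptic regularity. By Theorem \ref{thm:rate}, the spectrum of $\mathcal L$ lies in the half-plane where the real part is at least $\gamma_*\nu$.

The space $\mathcal X^{7/8}:=D(S^{7/8})$ contains $D(S)$ and embeds in $L^\infty\cap H^1$. So the nonlinearity is a bounded quadratic map from $\mathcal X^{7/8}$ to $\mathcal X$. In this situation the principle of linearized stability \cite[Theorem 5.1.1]{Hen81} states that small data in $\mathcal X^{7/8}$ give global solutions, which decay in $\mathcal X^{7/8}$ at any exponential rate below the spectral bound. We take the rate $\gamma_*\nu/2$. \qed

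\end{document}
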